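\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathcal E}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\genus}{genus}
\DeclareMathOperator{\valence}{valence}
\DeclareMathOperator{\spots}{spots}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
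\newtheorem{convention}[theorem]{Convention}

\title{The stable range for the homology of handlebody groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hatcher--Wahl proved that the homology of the genus $g$ handlebody group is stable in degrees up to about $g/2$. We raise this to about $2g/3$, with integer coefficients, and show that the new range is optimal. We also find an infinite family of odd-degree rational classes in the first degree beyond it. The main geometric step carries the degree filtration of Aygun--Miller from sphere systems to disc systems.
\end{abstract}
\maketitle

\section{Introduction}

The \emph{handlebody group} $\HH_g^s$ is the group of isotopy classes of orientation-preserving diffeomorphisms of a genus $g$ handlebody that fix pointwise $s$ disjoint discs in its boundary. These discs are called \emph{spots}. The group $\HH_g^1$ is a subgroup of the mapping class group $\Mod_g^1$ of a surface with one boundary component, and it surjects onto $\Aut(F_g)$. For $s\ge1$, attaching a solid torus along half of a spot gives a stabilization map $\HH_{g-1}^s\to\HH_g^s$. Hatcher--Wahl \cite{HW} proved that these groups satisfy homological stability.

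\begin{theorem}[Hatcher--Wahl]\label{HW}
The group $H_d(\HH_g^s;\Z)$ is independent of $g$ and of $s\ge1$ for $g\ge 2d+2$. For $g\ge2d+4$ one may include $s=0$.
\end{theorem}

To our knowledge, no range of slope greater than $1/2$ has been published, and the best possible slope has remained unknown. It is known for both neighboring families. For surfaces, Boldsen \cite{Bo} and Randal-Williams \cite{RW16} improved Harer's range \cite{Ha85} to slope $2/3$, which is optimal by relations of Morita \cite{Mo03}. For $\Aut(F_g)$, slope $2/3$ at the prime $2$ and its optimality are recent results of Wang \cite{Wa}. Our main results settle the question for handlebody groups.

\begin{theorem}\label{main}
Let $g,s\ge1$. Then
\begin{align*}
H_d(\HH_g^s,\HH_{g-1}^s;\Z)&=0\quad\text{for } d<\lfloor 2g/3\rfloor,\\
H_d(\HH_g^s,\HH_{g-1}^s;\Z[\tfrac12])&=0\quad\text{for } d<2g/3.
\end{align*}
\end{theorem}

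\begin{corollary}\label{closed}
For $g\ge2$, the group $H_d(\HH_g^s;\Z)$ is independent of $g$ and of $s\ge0$ in the range $3d\le 2g-4$. With $\Z[\frac12]$ coefficients this holds for $3d\le2g-2$.
\end{corollary}

\begin{theorem}\label{sharp}
Let $g,s\ge1$ and $d=\lfloor 2g/3\rfloor$.
\begin{enumerate}
\item If $3$ divides $g$, then $H_d(\HH_g^s,\HH_{g-1}^s;\Q)\ne0$.
\item If $g\equiv2,4,5,7 \pmod{12}$, then $H_d(\HH_g^s,\HH_{g-1}^s;\Z)$ is a nonzero finite $2$-group.
\item If $g=6m+2$, so that $d=4m+1$, then $H_d(\HH_g^s;\Q)\to H_d(\HH_{g+1}^s;\Q)$ is not injective. Moreover, $H_d(\HH_g^0;\Q)\ne0$.
\end{enumerate}
\end{theorem}

Thus the optimal slope is $2/3$, both integrally and rationally. The constant terms in Theorem \ref{main} cannot be improved either, even after discarding finitely many $g$.

The geometric idea comes from Aygun--Miller \cite{AM}. They extend Hatcher--Vogtmann's degree of a based graph \cite{HV98} to all sphere systems, including those whose complementary pieces have positive genus. They observe that the degree depends only on the \emph{pillar}, the spheres between the basepoint piece and the other pieces. The degree filtration can therefore be analyzed one pillar at a time, and a pillar that cuts off positive genus contributes nothing.

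We apply this filtration to disc systems in order to study a second complex, whose vertices are the ways to split a handlebody as a boundary connected sum. The degree of a disc system bounds the connectivity that this complex loses when we cut along the system. The pillar and the discs behind it make up for the loss with one dimension to spare. This shows that the splitting complex in genus $g$ is $(g-3)$-acyclic (Theorem \ref{split}). The analogous results for free groups and for surfaces are due to Hatcher--Vogtmann \cite{HV98} and Galatius--Kupers--Randal-Williams \cite{GKRW}. Our induction keeps track of a partition of the spots, a device that Looijenga \cite{Lo} used for separating curves.

Deducing improved stability from splitting complexes is the strategy of \cite{GKRW,Cell}. We use it in the Hopf algebra form introduced by Randal-Williams \cite{RW25}. The treatment of the prime $2$ through the subalgebra $\mathcal A(1)$ of the Steenrod algebra follows the idea of Wang \cite{Wa}, who works with $E_\infty$-algebras. We prove the braided statements that we need.

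\begin{remark}
For $g\equiv1,8,10,11\pmod{12}$, we do not decide in general whether the relative group in degree $\lfloor2g/3\rfloor$ vanishes.
\end{remark}

\section{Background}

This section introduces the complexes used in the paper and collects the facts that we take from the literature.

\subsection{Disc complexes}

A \emph{spotted handlebody} is an oriented handlebody $V$ with a nonempty finite set of spots. Let $\Sigma(V)$ be $\partial V$ with the interiors of the spots removed. The \emph{complexity} of $V$ is three times its genus plus its number of spots.

\begin{definition}
A \emph{disc} in $V$ is an isotopy class of simple closed curves in $\Sigma(V)$ that bound embedded discs in $V$ and are neither null-homotopic nor peripheral in $\Sigma(V)$. Let $\DD(V)$ be the complex whose simplices are the sets of discs with disjoint representatives. Let $\NN(V)$ be the full subcomplex on the non-separating discs.
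\end{definition}

Since $V$ is irreducible, the curves of a simplex bound disjoint embedded discs, uniquely up to isotopy. Cutting along a nonempty simplex produces spotted handlebodies $N$ of smaller complexity, each with $\chi(\Sigma(N))<0$.

We call $V$ \emph{based} if one spot $D$ is distinguished and is divided into left and right halves by a diameter $\delta$.

\begin{definition}
A \emph{wall} in a based handlebody $V$ is an isotopy class, relative to endpoints, of arcs $\alpha\subset\Sigma(V)$ with $\partial\alpha=\partial\delta$ such that $\alpha\cup\delta$ bounds a separating embedded disc in $V$. We require each side of this disc to have positive genus or to contain a spot other than $D$.
\end{definition}

Walls that are disjoint away from $\partial\delta$ cut $V$ into pieces ordered from left to right. Each piece is based: the two halves of its base spot are the adjacent walls or halves of $D$.

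\begin{definition}
A \emph{block structure} $P$ on $V$ is a partition of the spots other than $D$ into nonempty blocks, at most one of which is declared to be \emph{pinned}. Its \emph{weight} is
\[ w(V,P)=\genus(V)+|P|. \]
Let $T(V,P)$ be the complex whose vertices are the walls that have each block on a single side and the pinned block, if there is one, on the left. Vertices span a simplex if they have representatives that are disjoint away from $\partial\delta$.
\end{definition}

\subsection{Known connectivity results}

For a simplicial complex $X$, let $C(X)$ be its augmented chain complex, graded by the \emph{number of vertices} of a simplex. Let $\nu(X)$ be the lowest grading in which $C(X)$ has homology. Thus $\nu(X)\ge j$ means that $\widetilde H_i(X;\Z)=0$ for $i\le j-2$. We have $\nu(\emptyset)=0$, and $\nu(X)=\infty$ if $X$ is acyclic. Joins satisfy $\nu(X\star Y)\ge\nu(X)+\nu(Y)$.

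If $V$ is a ball, then $\DD(V)$ is the curve complex of a planar surface.

\begin{theorem}[Harer \cite{Ha86}]\label{harer}
If $V$ is a ball with $n$ spots, then $\nu(\DD(V))\ge n-3$.
\end{theorem}

The next result is essentially due to McCullough \cite{McC}. We include a proof because we need it with spots.

\begin{proposition}\label{contr}
If $V$ has positive genus, then every full subcomplex $X$ of $\DD(V)$ containing $\NN(V)$ is acyclic.
\end{proposition}

\begin{proof}
We first show that $\NN(V)$ is contractible. Fix a curve $e$ representing a vertex, and let $f\colon S^i\to\NN(V)$ be simplicial. Represent each $f(v)$ by a curve $\gamma_v$, in general position with the others and with $e$, so that adjacent vertices have disjoint curves.

In the universal cover of $V$, each lift of $\gamma_v$ bounds a separating disc. It therefore meets a fixed lift $\tilde e$ of $e$ an even number of times. Suppose some $\gamma_v$ meets $e$. Among the subarcs of $\tilde e$ with both endpoints on a single lift of some $\gamma_v$, choose a minimal one $J$, with endpoints on $\tilde\gamma_v$. A lifted curve disjoint from $\tilde\gamma_v$ meets $J$ an even number of times, and so misses $J$ by minimality. Hence the interior of the image of $J$ misses $\gamma_v$ and the curves of the neighbors of $v$. Also, $J$ meets $\tilde\gamma_v$ from the same side at both ends.

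Surgery of $\gamma_v$ along this arc gives two simple closed curves that are null-homotopic in $V$, and so bound discs. Their classes in $H_1(\partial V;\F_2)$ sum to $[\gamma_v]$, so one of them is non-separating. Replacing $\gamma_v$ by that curve changes $f$ by a homotopy and reduces the number of intersections with $e$. Eventually $f$ lands in the star of $e$.

Now filter $C(X)$ by the number of separating discs in a simplex. The associated graded complex is a sum, over the possibly empty simplices $\tau$ of separating discs, of shifts of $C(\NN(N_0)\star\dots\star\NN(N_k))$. Here the $N_i$ are the pieces of $V$ cut along $\tau$. Some piece has positive genus, so every summand is acyclic.
\end{proof}

We will also use the surgery flow lemma of Hatcher--Vogtmann \cite[Section 2]{HV17}.

\begin{lemma}\label{flow}
Assign a nonnegative integer to each vertex of a complex $X$, and let $Y$ be the full subcomplex on the vertices with value $0$. Suppose each vertex $u\notin Y$ is assigned a vertex $\Delta u$ of smaller value. Suppose each simplex $\sigma\not\subset Y$ has a preferred vertex $u_\sigma\notin Y$ such that $\sigma\cup\{\Delta u_\sigma\}$ is a simplex, and that $u_\tau=u_\sigma$ for every face $\tau$ containing $u_\sigma$. Then $Y$ is a deformation retract of $X$.
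\end{lemma}

\subsection{Known results on mapping class groups}

The homology groups of $\Mod_g^s$ and $\HH_g^s$ are finitely generated, by \cite{Ha86,McC} and the Birman exact sequence.

\begin{theorem}[Luft \cite{Lu}]\label{luft}
For $g\ge2$, the kernel of the surjection $\HH_g^0\to\Out(F_g)$ is generated by Dehn twists about curves that bound discs.
\end{theorem}

The remaining facts are needed only for Theorem \ref{sharp}. Recall that $H_1(\Mod_2^1;\Z)\cong\Z/10$ is generated by a non-separating twist.

\begin{theorem}[{Galatius--Kupers--Randal-Williams \cite[Sections 3 and 4]{GKRW}}]\label{gkrw}
Fix two boundary points on a genus $g$ surface with one boundary component. The complex of arcs between them that separate the surface into two pieces of positive genus is $(g-3)$-connected. Moreover, $H_2(\Mod_3^1,\Mod_2^1;\Z)\cong\Z$.
\end{theorem}

Let $\kappa_j$ be the rational Miller--Morita--Mumford class of degree $2j$. These classes are compatible with stabilization and with capping the boundary.

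\begin{theorem}\label{kappa}
\leavevmode
\begin{enumerate}
\item A nonzero polynomial in $\kappa_1,\kappa_2,\dots$ is nonzero on $\Mod_g^1$ for large $g$ \cite{Mi,Mo87}.
\item For odd $j$, the class $\kappa_j$ is a universal multiple of the $j$th Chern character class of the Hodge bundle, which is pulled back from $\Sp_{2g}(\Z)$ \cite{Mo87}.
\item For $g\ge2$, every $\kappa_j\in H^*(\Mod_g^0;\Q)$ is a polynomial in $\kappa_1,\dots,\kappa_{\lfloor g/3\rfloor}$ \cite{Mo03}.
\end{enumerate}
\end{theorem}

\section{Properties of degree}

Here we define the degree of a disc system and compare it with weight. Throughout, $V$ is based and $P$ is a block structure on it.

A simplex $\tau$ of $\DD(V)$ has a \emph{dual graph}, with an edge for each disc and a vertex for each piece of $V$ cut along $\tau$. Let $v_0$ be the vertex whose piece $O^\tau$ contains $D$. For a vertex $v$, let $\genus(v)$ be the genus of its piece and $\spots(v)$ the number of spots of $V$ on that piece.

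\begin{definition}
The \emph{degree} of $\tau$ is
\[ \deg(\tau)=\sum_{v\ne v_0}\bigl(\valence(v)+\spots(v)+2\genus(v)-2\bigr). \]
The \emph{pillar} of $\tau$ consists of the discs joining $v_0$ to another vertex. The \emph{frame} of $\tau$ consists of the pillar and the self-loops at $v_0$. We call $\tau$ a frame if it equals its frame.
\end{definition}

Apart from the term $\spots(v)$, degree and pillar are defined as in \cite{AM}. The next lemma is the disc version of the key lemma of that paper.

\begin{lemma}\label{remove}
Deleting a disc of the pillar of $\tau$ lowers the degree. Deleting any other disc preserves the degree and the pillar. Deleting a disc outside the frame preserves the frame.
\end{lemma}

\begin{proof}
The degree is minus the Euler characteristic of the part of $\Sigma(V)$ outside $O^\tau$. Deleting a disc of the pillar removes a piece of negative Euler characteristic from this part. Deleting another disc either glues $O^\tau$ to itself or glues non-base pieces along a spot. Neither operation changes this Euler characteristic or the pillar, and the second leaves the self-loops at $v_0$ unchanged.
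\end{proof}

\begin{convention}\label{conv}
For a frame $\tau$, let $\ell$ be the number of self-loops at $v_0$, and let $N_1,\dots,N_k$ be the pieces other than $O^\tau$. Let $N_i$ have genus $h_i$, meet $b_i\ge1$ discs of the pillar, and contain $m_i$ spots of $V$. Then $\deg(\tau)=\sum_i(b_i+m_i+2h_i-2)$.
\end{convention}

\begin{lemma}\label{loss}
Let $\tau$ be a frame. There is a block structure $P^\tau$ on $O^\tau$ such that $T(O^\tau,P^\tau)$ is the subcomplex of $T(V,P)$ of walls disjoint from $\tau$, and
\[ w(O^\tau,P^\tau)\ge w(V,P)-\deg(\tau). \]
The inequality is strict if some $N_i$ contains two spots from one block of $P$.
\end{lemma}

\begin{proof}
Form a graph with one node for each block of $P$, one for each self-loop at $v_0$, and one for each $N_i$. For every spot of $V$ on $N_i$, join $N_i$ to the block of that spot. Each non-base spot of $O^\tau$ determines a node, since it is a spot of $V$, a side of a self-loop, or a disc adjacent to some $N_i$. Every component of the graph contains such a node. Let $P^\tau$ be the partition by components, with the component of the pinned block pinned.

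A wall disjoint from $\tau$ lies in $O^\tau$. A wall of $O^\tau$ separates $V$ exactly when it keeps together the two sides of each self-loop and keeps together the discs adjacent to each $N_i$. It then respects $P$ exactly when it respects $P^\tau$. A side with no genus and no non-base spots in $V$ contains no disc of $\tau$, so the nontriviality conditions in $V$ and $O^\tau$ agree. This proves the first claim.

Counting nodes and edges gives $|P^\tau|\ge|P|+\ell+k-\sum m_i$, with strict inequality if there is a double edge. We also have
\[ \genus(V)=\genus(O^\tau)+\ell+\sum_i(h_i+b_i-1). \]
Hence the weight drops by at most $\sum_i(h_i+b_i+m_i-2)\le\deg(\tau)$, and by less if there is a double edge.
\end{proof}

\section{New connectivity results}

The goal of this section is the bound $\nu(T(V,P))\ge w(V,P)-1$. We begin with three planar complexes. The argument is the standard one for adding a boundary component to a curve complex; compare \cite{Ha86,HV17}.

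\begin{lemma}\label{planar}
Let $V$ be a ball with $n$ spots.
\begin{enumerate}
\item Let $S$ be a set of at least two spots. The full subcomplex of $\DD(V)$ on the discs with a member of $S$ on each side has $\nu\ge n-3$.
\item Let $a,a',b$ be distinct spots. The full subcomplex of $\DD(V)$ on the discs with $a,a'$ on one side and $b$ on the other has $\nu\ge n-3$.
\item If $V$ is based and every block of $P$ is a single spot, then $\nu(T(V,P))\ge n-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call the complex $X$ and induct on $n$. We may assume $n\ge4$ in (1) and (2), and $n\ge3$ in (3). Choose a spot $z$ that is, respectively, outside $S$, outside $\{a,a',b\}$, or neither the base spot nor pinned. This is possible except in (1) when $S$ contains every spot, and that case is Theorem \ref{harer}.

Call a vertex \emph{special} if it becomes boundary-parallel when the spot $z$ is forgotten. In (1) and (2), such a vertex cuts off a pair of pants containing $\partial z$ and the boundary of one other spot, which lies in $S$ or equals $b$. In (3), it is a wall with only $z$ on one side. Special vertices exist in each case. The region cut off by a special vertex contains no other vertex. Hence no two special vertices are adjacent, as their regions would be nested. The link of a special vertex $v$ is a complex of the same kind with $n-1$ spots.

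Let $X'$ be the full subcomplex on the non-special vertices. We claim that $X'$ deformation retracts onto the link of $v$. In the region cut off by $v$, choose an arc $\gamma$ from $z$ to the other spot, or in (3) to the adjacent half of $\partial D$. The link of $v$ is spanned by the vertices of $X'$ that miss $\gamma$.

Put each simplex in minimal position with $\gamma$, and assign to a vertex its number of intersections with $\gamma$. Obtain $\Delta u$ from $u$ by pushing its intersection point nearest $z$ along $\gamma$ and across $z$. This does not change the isotopy class after $z$ is forgotten, so $\Delta u$ lies in $X'$. Prefer the vertex of a simplex that meets $\gamma$ nearest $z$. Lemma \ref{flow} now proves the claim.

The union of $X'$ with the star of one special vertex is therefore contractible. Collapsing it leaves the wedge of the suspensions of the links of the other special vertices. Thus $\nu(X)$ is at least one more than the bound for $n-1$ spots.
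\end{proof}

In the remaining cases we compare $T(V,P)$ with a complex of discs.

\begin{definition}
We say $(V,P)$ has \emph{type I} if $V$ has positive genus, and then we set $\EE=\NN(V)$. We say it has \emph{type II} if $V$ is a ball and some block contains two spots. In that case we fix two such spots $a,a'$ and let $\EE$ be the full subcomplex of $\DD(V)$ on the discs separating both of them from $D$.
\end{definition}

\begin{lemma}\label{pillar}
Let $(V,P)$ have type I or II, and let $\tau$ be a nonempty frame in $\EE$. Let $\EE_i$ be the full subcomplex of $\DD(N_i)$ on the vertices of $\EE$. Then
\[ |\tau|+\sum_{i=1}^k\nu(\EE_i)+w(O^\tau,P^\tau)\ge w(V,P)+1. \]
\end{lemma}

\begin{proof}
Consider type I. Each $\EE_i$ contains $\NN(N_i)$. If some $h_i>0$, then $\nu(\EE_i)=\infty$ by Proposition \ref{contr}. So assume every $N_i$ is a ball. The discs of $\tau$ are non-separating, so $b_i\ge2$. A disc in $N_i$ is non-separating in $V$ exactly when it has a disc of the pillar on each side. Lemma \ref{planar}(1) gives $\nu(\EE_i)\ge b_i+m_i-3$. Therefore
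\[ |\tau|+\sum_i\nu(\EE_i)\ge\ell+\sum_i(2b_i+m_i-3)\ge\ell+k+\deg(\tau)\ge\deg(\tau)+1, \]
and Lemma \ref{loss} finishes this case.

In type II, disjoint vertices of $\EE$ are nested, so $\tau$ is a single disc and $\deg(\tau)=m_1-1$. Lemma \ref{planar}(2) gives $\nu(\EE_1)\ge m_1-2$. Hence $|\tau|+\nu(\EE_1)\ge\deg(\tau)$. Since $a$ and $a'$ lie on $N_1$, the inequality of Lemma \ref{loss} is strict.
\end{proof}

\begin{theorem}\label{split}
For every based handlebody $V$ and block structure $P$, we have
\[ \nu(T(V,P))\ge w(V,P)-1. \]
\end{theorem}

\begin{proof}
Write $T=T(V,P)$ and $w=w(V,P)$, and induct on the complexity of $V$. By Lemma \ref{planar}(3), we may assume $(V,P)$ has type I or II. Let $Z\subset T\star\EE$ consist of the simplices $\sigma\star\tau$ in which the walls of $\sigma$ are disjoint from the discs of $\tau$. Either factor may be empty.

First filter $C(Z)/C(\EE)$ by the number of walls. The associated graded complex is a sum, over nonempty simplices $\sigma$ of $T$, of shifts of $C(\EE_\sigma)$, where $\EE_\sigma\subset\EE$ is spanned by the discs disjoint from $\sigma$. In type I, $\EE_\sigma$ is the join of the complexes $\NN$ of the pieces cut out by $\sigma$, and it is acyclic by Proposition \ref{contr}. In type II, one piece contains both $a$ and $a'$, and the curve parallel to its base spot is a cone point of $\EE_\sigma$. Thus $\nu(Z)=\nu(\EE)$.

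In type I this number is infinite. In type II, $V$ has at least $w+2$ spots, so Lemma \ref{planar}(2) gives $\nu(\EE)\ge w-1$. In both cases $\nu(Z)\ge w-1$.

Next, $C(Z)/C(T)$ has a basis of simplices $\sigma\star\tau$ with $\tau\ne\emptyset$. Filter it by $\deg(\tau)$, and within each degree by the number of self-loops of $\tau$ at $v_0$. By Lemma \ref{remove}, this is a finite filtration by subcomplexes, and the graded differential deletes exactly the walls and the discs outside the frame. By Lemma \ref{loss}, the associated graded complex is the sum, over nonempty frames $\tau$ in $\EE$, of the complexes
\[ C\bigl(T(O^\tau,P^\tau)\star\EE_1\star\dots\star\EE_k\bigr) \]
shifted up by $|\tau|$. By induction and Lemma \ref{pillar}, each summand has homology only in gradings at least
\[ |\tau|+\bigl(w(O^\tau,P^\tau)-1\bigr)+\sum_i\nu(\EE_i)\ge w. \]
So both outer terms of the exact sequence
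\[ H_{j+1}\bigl(C(Z)/C(T)\bigr)\to H_j\bigl(C(T)\bigr)\to H_j\bigl(C(Z)\bigr) \]
vanish for $j<w-1$.
\end{proof}

\section{Stability Hopf algebras}

This section contains the algebra that converts Theorem \ref{split} into a stable range. Coefficients lie in a field $\F$.

\subsection{The spectral sequence}

A \emph{braided family} is a braided strict monoidal groupoid $\bigsqcup_{g\ge0}G_g$ whose objects are the natural numbers under addition. We require that $G_0$ is trivial and that each $H_d(G_g)$ is finite-dimensional. Let $\beta\in G_2$ be the braiding.

The normalized chains $R=\bigoplus_gC_*(BG_g)$ form an augmented differential graded algebra. It has a second grading by $g$, which we call genus. Let $\sigma\in C_0(BG_1)$ be the vertex. Put
\[ A_{g,n}=\bigl(\Tor^R(\F,\F)_{g,n}\bigr)^\vee, \]
where $n$ is the total degree in the bar complex.

Deconcatenation makes $\Tor^R(\F,\F)$ a coalgebra. The braiding makes the product of the groupoid a monoidal functor, which induces a compatible multiplication. Thus $A$ is a connected Hopf algebra, contravariant in the family; see \cite{RW25}. We call the family \emph{Koszul} if $A_{g,n}=0$ for $n<g$.

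The bar complex shows that $A_{1,1}$ is spanned by the dual $x$ of $\xi=[\sigma]$. It also shows that $A_{2,2}$ is dual to the cokernel of $H_1(G_1)\to H_1(G_2)$; the two stabilization maps give the same cokernel because they are conjugate. Over $\F_2$ we have
\begin{equation}\label{square}
\xi^2=[\beta].
\end{equation}
By naturality, it is enough to check this for the braid groups. There $R$ is the free $E_2$-algebra on $\sigma$, so its bar construction is the free associative algebra on $\xi$ \cite[Section 13]{Cell}. Both sides of \eqref{square} are then the nonzero element in bidegree $(2,2)$.

Let $Q$ be the cone of right multiplication by $\sigma$ on $R$. It is a left $R$-module with $H_{g,d}(Q)=H_d(G_g,G_{g-1})$ for $g\ge1$. The dual of $\Tor^R(\F,Q)$ is the cyclic left $A$-module $L$ with basis $1,x$. The cobar construction on the bar construction of $Q$ is quasi-isomorphic to $Q$. Filtering it by cobar length and dualizing gives a natural spectral sequence
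\begin{equation}\label{ss}
E^2_{p,g,d}=\Tor^A_p(\F,L)_{g,d+p}\ \Longrightarrow\ H^d(G_g,G_{g-1}).
\end{equation}
The $r$th differential lowers $p$ by $r$, preserves $g$, and raises $d$ by $1$. The filtration is finite in each genus.

Define the \emph{excess} of the bidegree $(g,n)$ to be $3n-2g$. The term $E^2_{p,g,d}$ then has excess $3p+(3d-2g)$. The next lemma is modeled on the proof of Adams's vanishing theorem \cite{Ad}.

\begin{lemma}\label{change}
Suppose the family is Koszul. Let $B\subset A$ be a Hopf subalgebra containing $A_{1,1}$ and $A_{2,2}$, and let $I=\ker(\F\otimes_BA\to\F)$. Suppose $\Tor_p^B(\F,L)$ lies in excess at least $3p+c$ for all $p$. Then:
\begin{enumerate}
\item $\Tor_p^A(\F,L)$ lies in excess at least $3p+c$;
\item $\Tor_p^B(\F,L)\to\Tor_p^A(\F,L)$ is injective in excess less than $3p+c+3$;
\item in excess $3p+c$ there is a natural exact sequence
\[ \Tor_p^B(\F,L)\to\Tor_p^A(\F,L)\to I_{3,3}\otimes\Tor_{p-1}^A(\F,L). \]
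\end{enumerate}
\end{lemma}

\begin{proof}
The module $I$ is supported in bidegrees with $n\ge g\ge1$ other than $(1,1)$ and $(2,2)$. These have excess at least $3$, with equality only at $(3,3)$. Since $A$ is free over $B$ \cite[Theorem 4.4]{MM}, there is an exact sequence
\[ \Tor_p^A(I,L)\to\Tor_p^B(\F,L)\to\Tor_p^A(\F,L)\to\Tor_{p-1}^A(I,L). \]
For a submodule $W\subset I$, filtering by genus shows that $\Tor_p^A(W,L)$ vanishes in every bidegree in which $W\otimes\Tor_p^A(\F,L)$ does. Now (1) follows by induction on $p$, and (2) follows from (1). The part of $I$ of excess at least $4$ is a submodule whose quotient is the trivial module $I_{3,3}$. By (1), its $\Tor_{p-1}$ vanishes in excess $3p+c$. This gives (3).
\end{proof}

\subsection{Two vanishing lines}

The first assertion of the next proposition is a form of \cite[Theorem 18.1]{Cell}.

\begin{proposition}\label{odd}
Suppose the family is Koszul and $H_1(G_1)\to H_1(G_2)$ is onto. Then $H^d(G_g,G_{g-1})=0$ for $3d<2g$. For $k\ge1$ there is a natural injection
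\[ H^{2k}(G_{3k},G_{3k-1})\to (A_{3,3})^{\otimes k}, \]
which is an isomorphism for $k=1$.
\end{proposition}

\begin{proof}
Here $A_{2,2}=0$, so $B=\F[x]/(x^2)$ is a Hopf subalgebra over which $L$ is free of rank one. Lemma \ref{change} applies with $c=0$ and $I_{3,3}=A_{3,3}$. Part (1) and \eqref{ss} give the vanishing.

By part (3) and induction, the excess $3p$ part of $\Tor_p^A(\F,L)$ embeds naturally in $(A_{3,3})^{\otimes p}$. In particular it lies in genus $3p$. So only $p=k$ contributes to $(g,d)=(3k,2k)$. No differential enters this term, because the terms with smaller $d$ vanish. This gives the injection.

For $k=1$, no differential leaves the term either. Since $A_{2,2}=0$, a basis of $A_{3,3}$ consists of minimal generators of $\ker(A\to L)$. Hence $\Tor_1^A(\F,L)_{3,3}\cong A_{3,3}$.
\end{proof}

For handlebody groups, this surjectivity hypothesis fails at the prime $2$. There we use the Hopf algebra
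\[ \mathcal A(1)=\F_2\langle x,y\rangle/(x^2,\ y^2+xyx), \qquad x=\mathrm{Sq}^1,\quad y=\mathrm{Sq}^2. \]
Its primitives are spanned by $x$ and $xy+yx$. Its cohomology is
\[ \F_2[h_0,h_1,a,b]/(h_0h_1,\ h_1^3,\ h_1a,\ a^2+h_0^2b), \]
with generators in bidegrees $(p,g)=(1,1),(1,2),(3,7),(4,12)$ \cite[Section 3.1]{Ra}. The long exact sequence for $L$ has connecting map $h_0$. It follows that $\Tor_p^{\mathcal A(1)}(\F_2,L)$ is nonzero in degree $g$ exactly when
\begin{equation}\label{chart}
(p,g)\in\{(0,0),(1,2),(1,3),(2,4),(2,5),(3,7)\}+j\,(4,12)\quad\text{for some } j\ge0.
\end{equation}
In particular, $g\ge3p-2$ for all these classes.

\begin{proposition}\label{two}
Let $\F=\F_2$ and suppose the family is Koszul. Suppose the cokernel of $H_1(G_1)\to H_1(G_2)$ is one-dimensional and spanned by $\beta$, and that $H_1(G_1)\to H_1(G_3)$ is onto.
\begin{enumerate}
\item We have $H^d(G_g,G_{g-1})=0$ for $d<\lfloor2g/3\rfloor$.
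\item If $H^2(G_4,G_3)\ne0$, then $H^{\lfloor2g/3\rfloor}(G_g,G_{g-1})\ne0$ for $g\equiv2,4,5,7\pmod{12}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $y$ span $A_{2,2}$. By \eqref{square}, its coproduct is $y\otimes1+x\otimes x+1\otimes y$. So $x$ and $y$ generate a cocommutative Hopf subalgebra $B$. It is supported in bidegrees $(g,g)$, where excess equals genus. The element $x^2\in A_{2,2}$ is primitive and $y$ is not, so $x^2=0$.

We next show that $z=xy+yx$ is nonzero. Choose a $1$-cycle $u$ of genus $1$ such that $\sigma\beta$ is homologous to $\sigma^2u$. Put $\beta'=\beta+\sigma u$, and choose $v$ with $\partial v=\sigma\beta'$. Then $[\sigma|\beta']+[v]$ is a bar cycle of bidegree $(3,3)$. Its reduced coproduct is $[\sigma]\otimes[\beta']$, which represents $\xi\otimes\xi^2$. Thus $xy$ and $yx$ take different values on it.

A direct calculation shows that $z$ is primitive, and that $y^2$ and $xyx=xz$ both have reduced coproduct $x\otimes z+z\otimes x$. Hence $r=y^2+xyx$ is primitive, and $B/(r)$ is a Hopf algebra quotient of $\mathcal A(1)$. Since $r$ has genus $4$, the elements $x$ and $z$ survive in $B/(r)$. A map of connected coalgebras that is injective on primitives is injective. Therefore $B/(r)=\mathcal A(1)$.

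Let $K$ be the Hopf kernel of $B\to\mathcal A(1)$. Then $B$ is free over $K$ and $B\otimes_K\F=\mathcal A(1)$ \cite[Section 4]{MM}. The augmentation ideal of $K$ lies in genus at least $4$. So
\[ \Tor_i^B(\F,\mathcal A(1))=\Tor_i^K(\F,\F) \]
lies in genus at least $4i$. By \eqref{chart}, the $j$th term of the minimal $\mathcal A(1)$-resolution of $L$ is generated in genus at least $3j-2$. Applying $\Tor^B(\F,-)$ to this resolution shows that $\Tor_p^B(\F,L)$ lies in genus at least $3p-2$.

Lemma \ref{change} now applies with $c=-2$. The $E^2$ page of \eqref{ss} therefore vanishes for $3d<2g-2$, that is, for $d<\lfloor2g/3\rfloor$. This proves (1).

For (2), we first show that $r=0$. Otherwise $B$ agrees with $B'=\F\langle x,y\rangle/(x^2)$ in genus at most $4$. The kernel of $B'\to L$ is the free left module on $y$ and $yx$. So $\Tor_p^B(\F,L)$ has no class of excess $3p-2$ in genus at most $4$. By Lemma \ref{change}(3) and induction on genus, the same holds for $\Tor_p^A(\F,L)$. Then \eqref{ss} gives $H^2(G_4,G_3)=0$, contrary to the hypothesis.

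Thus $B=\mathcal A(1)$. For each $g$ in the statement, \eqref{chart} provides a class with $g-p=\lfloor2g/3\rfloor$ and $g\le3p$. By Lemma \ref{change}(2), its image in $\Tor_p^A(\F,L)_{g,g}$ is nonzero. A differential entering this term starts below the vanishing line. A differential leaving it ends in a bidegree $(g,n)$ with $n<g$, where $\Tor^A(\F,L)$ vanishes because the family is Koszul. So the class survives.
\end{proof}

\section{New stability results}

We now verify the hypotheses of the previous section for handlebody groups and prove the theorems of the introduction.

\subsection{The stable range}

Model the genus $g$ handlebody as a cube with $g$ handles attached to its top face. The other five faces form the base spot. Placing cubes side by side, and moving them around one another, makes $\bigsqcup\HH_g^1$ a braided subfamily of $\bigsqcup\Mod_g^1$. Let $R$ be its algebra of chains over $\F$. For $s\ge2$, place the other $s-1$ spots to the left of all the handles. Then $M^s=\bigoplus_gC_*(B\HH_g^s)$ is a right $R$-module.

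\begin{lemma}\label{koszul}
Both $\Tor^R(\F,\F)_{g,n}$ and $\Tor^R(M^s,\F)_{g,n}$ vanish for $n<g$.
\end{lemma}

\begin{proof}
We use the usual description of the bar construction by splitting complexes \cite[Section 17]{Cell}. Let $V$ have genus $g\ge1$ and one spot, and put $T=T(V,\emptyset)$. A simplex with $p-1$ vertices cuts $V$ into pieces of positive genera $g_1,\dots,g_p$. Diffeomorphisms of the pieces can be glued together, so $\HH_g^1$ is transitive on the simplices of each such type.

A mapping class that fixes the arcs of a simplex also fixes the corresponding embedded discs up to isotopy. So the stabilizer is $\HH_{g_1}^1\times\dots\times\HH_{g_p}^1$. Deleting a wall multiplies two adjacent factors. By Shapiro's lemma, the normalized bar complex therefore computes the hyperhomology
\[ \Tor^R(\F,\F)_{g,n}\cong H_{n-1}\bigl(\HH_g^1;C(T)\otimes\F\bigr). \]
This vanishes for $n<g$, since $\nu(T)\ge g-1$ by Theorem \ref{split}.

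Now let $V$ have $s\ge2$ spots, and let $P$ consist of one pinned block. The orbits of simplices of $T(V,P)$ with $p$ vertices have stabilizers $\HH_{g_0}^s\times\HH_{g_1}^1\times\dots\times\HH_{g_p}^1$, where $g_0\ge0$ and the other $g_i$ are positive. As before,
\[ \Tor^R(M^s,\F)_{g,n}\cong H_n\bigl(\HH_g^s;C(T(V,P))\otimes\F\bigr). \]
Here the weight is $g+1$, so $\nu(T(V,P))\ge g$.
\end{proof}

\begin{lemma}\label{abel}
The cokernel of $H_1(\HH_1^1;\Z)\to H_1(\HH_g^1;\Z)$ is $\Z/2$, generated by $\beta$, for $g=2$. It is zero for $g=3$. The twist about a non-separating disc is zero in $H_1(\HH_3^1;\Z)$.
\end{lemma}

\begin{proof}
Let $g\ge2$. We claim that the kernel of $\HH_g^1\to\Aut(F_g)$ is generated by twists about curves bounding discs, including $\partial D$. By Theorem \ref{luft} and the Birman exact sequence, it suffices to consider the kernel of $\pi_1(U\partial V)\to F_g$, where $U\partial V$ is the unit tangent bundle. That kernel is normally generated by the fiber and lifts of $g$ simple meridian loops. The corresponding mapping classes are products of twists of the stated kind.

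The twist about a non-separating disc is conjugate into $\HH_1^1$. So is the twist about a curve cutting off genus one away from $D$. Suppose a disc-bounding curve cuts off genus $j\ge2$ away from $D$. It bounds a four-holed sphere together with the two sides of a non-separating disc and a disc cutting off genus $j-1$. Of the three interior curves of a lantern relation there, one cuts off genus one and two are non-separating. All three bound discs.

By induction on $j$, the classes of all these twists come from $H_1(\HH_1^1)$. So the cokernel is the quotient of $H_1(\Aut(F_g))$ by the inversion of a generator. For $g=3$, the determinant gives $H_1(\Aut(F_3))\cong\Z/2$, and the quotient is zero. For $g=2$, we have $H_1(\Aut(F_2))\cong H_1(\GL_2(\Z))\cong(\Z/2)^2$. This is detected by the determinant and the sign character of $\GL_2(\F_2)\cong S_3$. Only the determinant is nontrivial on the inversion, while both characters are nontrivial on $\beta$.

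Finally, cut the genus $3$ handlebody into two balls along four non-separating discs. All seven curves of a lantern relation on the ball not containing $D$ bound non-separating discs. Their common class $t$ satisfies $4t=3t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The homology groups are finitely generated. It therefore suffices to prove vanishing over $\F_2$ for $3d-2g<-2$, and over the other prime fields for $3d-2g<0$. For $s=1$, this follows from Lemmas \ref{koszul} and \ref{abel} together with Propositions \ref{odd} and \ref{two}.

For $s\ge2$, the relative homology is that of the derived tensor product $M^s\otimes_RQ$. Filtering $Q$ by genus gives a spectral sequence converging to it that starts from $\Tor^R(M^s,\F)\otimes H(Q)$. The first factor has nonnegative excess by Lemma \ref{koszul}. So the vanishing line for $Q$ holds here too.
\end{proof}

\begin{proof}[Proof of Corollary \ref{closed}]
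Let $d$ be in the stated range. For $s\ge1$, Theorem \ref{main} shows that all stabilization maps from genus $g$ onward are isomorphisms on $H_d$. Forgetting a non-base spot commutes with stabilization and is split surjective. In large genus its source and target are isomorphic finitely generated groups by Theorem \ref{HW}, so it is an isomorphism. Any spot can serve as the base. Hence every forgetful map $H_d(\HH_g^{s+1})\to H_d(\HH_g^s)$ with $s\ge1$ is an isomorphism.

For the last spot we use the method of \cite{RW16}. The ordered tuples of disjoint oriented parametrized discs in $\partial V$ form a semisimplicial space with weakly contractible realization. Take homotopy orbits for the group of orientation-preserving diffeomorphisms of $\partial V$ that extend over $V$. For $g\ge2$, this group and the stabilizers have contractible components. We obtain a spectral sequence
\[ E^1_{p,q}=H_q(\HH_g^{p+1})\ \Longrightarrow\ H_{p+q}(\HH_g^0). \]
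For $q\le d$, all face maps $\partial_i$ between these groups are isomorphisms. The identity $\partial_i\partial_i=\partial_i\partial_{i+1}$ shows that the face maps out of $E^1_{p,q}$ agree when $p\ge2$. The identity $\partial_0\partial_2=\partial_1\partial_0$ then gives the same for $p=1$. In these rows, $E^2_{0,q}=H_q(\HH_g^1)$ and $E^2_{p,q}=0$ for $p>0$. Hence $H_d(\HH_g^1)\cong H_d(\HH_g^0)$.
\end{proof}

\subsection{Optimality}

The rational classes come from a comparison with surfaces.

\begin{proposition}\label{compare}
For every $k\ge1$, the restriction map
\[ H^{2k}(\Mod_{3k}^1,\Mod_{3k-1}^1;\Q)\to H^{2k}(\HH_{3k}^1,\HH_{3k-1}^1;\Q) \]
is injective.
\end{proposition}

\begin{proof}
The surface family is Koszul, by Theorem \ref{gkrw} and the argument of Lemma \ref{koszul}. So Proposition \ref{odd} applies to both families over $\Q$. By its naturality, it suffices to treat $k=1$.

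By Lemma \ref{abel}, the class in $H_1(\HH_2^1;\Z)$ of a twist about a non-separating disc is the boundary of a class $\mu\in H_2(\HH_3^1,\HH_2^1;\Z)$. The image of $\mu$ in $H_2(\Mod_3^1,\Mod_2^1;\Z)\cong\Z$ has nonzero boundary in $H_1(\Mod_2^1;\Z)$. It is therefore nonzero, and it spans rationally. Dualizing gives the result.
\end{proof}

\begin{lemma}\label{four}
We have $H^2(\HH_4^1,\HH_3^1;\F_2)\ne0$.
\end{lemma}

\begin{proof}
Let $e\in H^2(\GL_4(\F_2);\F_2)$ classify the nontrivial double cover of $\GL_4(\F_2)\cong A_8$. The $105$ transvections correspond to products of four disjoint transpositions, which lift to involutions. The other $210$ involutions correspond to products of two disjoint transpositions, which lift to elements of order $4$.

The only nontrivial double cover of $\GL_3(\F_2)$ is $\mathrm{SL}_2(\F_7)$, in which involutions lift to elements of order $4$. Since $\GL_3(\F_2)$ contains transvections, $e$ restricts to zero on it.

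Pull $e$ back along the action of $\HH_4^1$ on $H_1(V;\F_2)$. The commuting elements $\beta\oplus1$ and $1\oplus\beta$ map to two transvections whose product is an involution of the other class. Their lifts do not commute, so the pullback of $e$ is nonzero. It vanishes on $\HH_3^1$, so it comes from a nonzero relative class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
The groups $\HH_g^1$ are retracts of the groups $\HH_g^s$, compatibly with stabilization. So we may take $s=1$ when proving nonvanishing.

For (2), Proposition \ref{two} and Lemma \ref{four} give nonvanishing over $\F_2$. The integral groups in lower degrees vanish by Theorem \ref{main}, so the integral group in degree $d$ is nonzero. Since $d<2g/3$, the same theorem shows that it is a finite $2$-group.

For (1) and (3), fix $k\ge1$. By Theorem \ref{kappa}(3), some homogeneous polynomial
\[ \Phi=\kappa_k-f(\kappa_1,\dots,\kappa_{k-1}) \]
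vanishes on $\Mod_{3k-1}^0$. It is nonzero in large genus by Theorem \ref{kappa}(1). Proposition \ref{odd} shows that $H^{2k}(\Mod_g^1;\Q)\to H^{2k}(\Mod_{g-1}^1;\Q)$ is injective for $g>3k$. Hence $\Phi$ is nonzero on $\Mod_{3k}^1$.

Let $X$ be the homotopy pushout of
\[ B\Mod_{3k}^1\leftarrow B\Mod_{3k-1}^1\to B\Mod_{3k-1}^0, \]
and let $Y$ be the corresponding pushout for handlebody groups. Each $\kappa_j$ extends over $X$ by the Mayer--Vietoris sequence. For odd $j$, we use Theorem \ref{kappa}(2) to choose an extension pulled back along $X\to B\Sp_{6k}(\Z)$. The resulting class $\Phi\in H^{2k}(X;\Q)$ lifts to a nonzero class
\[ u\in H^{2k}(X,B\Mod_{3k-1}^0;\Q)\cong H^{2k}(\Mod_{3k}^1,\Mod_{3k-1}^1;\Q). \]
By Proposition \ref{compare}, its restriction
\[ u'\in H^{2k}(Y,B\HH_{3k-1}^0;\Q)\cong H^{2k}(\HH_{3k}^1,\HH_{3k-1}^1;\Q) \]
is nonzero. This proves (1).

Now let $k=2m+1$. The odd classes $\kappa_j$ are known to vanish on handlebody groups (see \cite{GT}), and we need the same on $Y$. The map $Y\to B\Sp_{6k}(\Z)$ factors through the stabilizer of the Lagrangian $\ker(H_1(\partial V)\to H_1(V))$. Over this stabilizer, the Hodge bundle is the complexification of a flat real bundle, so its rational Chern classes vanish. Thus our odd classes $\kappa_j$ vanish on $Y$.

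Since $k$ is odd, every monomial of $\Phi$ contains an odd $\kappa_j$. So $u'$ maps to zero in $H^{2k}(Y;\Q)$. It is therefore the coboundary of a nonzero class in $H^{2k-1}(\HH_{3k-1}^0;\Q)$. The pullback of that class to $\HH_{3k-1}^1$ also has coboundary $u'\ne0$, so it does not extend to $\HH_{3k}^1$. As $3k-1=6m+2$ and $2k-1=4m+1$, dualizing proves (3).
\end{proof}

\end{document}
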